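# Uniform error bounds for numerical Calabi–Yau metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the $\nu$-balanced metric of level $k$ on a polarized Calabi–Yau manifold has volume form error $\sigma_k\le C/k^2$, and lies within $L^1$ distance $C\log(k+1)/k^2$ of the Ricci-flat metric. The constant depends only on the dimension and a diameter bound. The estimates therefore persist through conifold degenerations and hold on the singular limit. The exponent $2$ is optimal. The same bounds hold for any algebraic metric once its T-map residual is added.

## 1 Introduction

The Ricci-flat metrics provided by Yau's theorem [1] are in practice known only through approximations. A standard one is Donaldson's $\nu$-balanced metric [2], built from the sections of the $k$-th power of an ample line bundle. Douglas, Karp, Lukic and Reinbacher [3] showed how to compute it on the hypersurfaces

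$$X_\psi=\Big\{\sum_{i=0}^{n+1} Z_i^{n+2}=(n+2)\psi\prod_{i=0}^{n+1} Z_i\Big\}\subset\mathbb P^{n+1}.\tag{1.1}$$

They measured the $L^1$ error $\sigma_k$ of its volume form, and on a smooth quintic fitted it by $\alpha/k^2+\beta/k^3$. They also asked for an error bound in terms of the parameters of the problem.

On a fixed smooth manifold, balanced metrics converge smoothly to the Ricci-flat metric by work of Wang [4] and Keller [5]. The Bergman kernel expansion then gives the rate $1/k^2$. This argument depends on high derivatives of the curvature, so it gives nothing uniform near a conifold point, where even optimized algebraic metrics lose accuracy [6]. For singular measures, Berman, Boucksom, Guedj and Zeriahi [7] proved weak convergence of currents, with no rate. Zhou's uniform estimates for Bergman metrics [8] assume bounded sectional curvature. More recently, [9] treats the large complex structure limit at fixed $k$, and [10] certifies one approximate metric on the Fermat quartic. We know of no earlier bound for $\sigma_k$ that is uniform through a degeneration.

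In this work we prove such a bound, with the optimal rate. The proof uses neither the Bergman expansion nor an implicit function theorem. Jensen's inequality bounds Gaussian averages of the approximate metric from below, and its cohomology class forces near equality almost everywhere. A second use of Jensen's inequality removes the averaging. Estimating sections by local mean values is familiar from Berman's local Morse inequalities [11]. What we add is control of the defect in these estimates, to second order.

Section 2 reviews the T-map and states the results. The main estimate is proved in Section 3, and Section 4 derives the error bounds from it.

Following [3], we first say what we require of an approximation.

1. **Accuracy.** We bound $\sigma_k$, and also the distance to the Ricci-flat metric itself. Integral norms are forced on us. At a node of (1.1), the ratio of any algebraic volume form to the Calabi–Yau one tends to zero, so its uniform error never becomes small.
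2. **Control.** The bound should hold for every $k$, with a constant that survives degeneration.
3. **Robustness.** It should apply to the output of a computation, which is never exactly balanced.

## 2 T-map

Let $X$ be a compact Calabi–Yau $n$-fold with holomorphic volume form $\Omega$. Let $L$ be ample, and put $V=L^n/n!$. Let $\omega=i g_{i\bar\jmath}\,dz^i\wedge d\bar z^j$ be the Ricci-flat form in $2\pi c_1(L)$. We measure lengths with $g_{i\bar\jmath}\,dz^id\bar z^j$. The probability measure $\nu$ proportional to $\Omega\wedge\bar\Omega$ is also proportional to $\omega^n$.

Throughout, $L^k$ is globally generated and $N=\dim H^0(X,L^k)$. A hermitian inner product $h$ on $H^0(X,L^k)$, with orthonormal basis $s=(s_1,\dots,s_N)$, defines

$$K=\log|s|^2,\qquad \omega_h=\frac ik\,\partial\bar\partial K,\qquad 
T(h)_{\alpha\bar\beta}=N\int_X\frac{s_\alpha\bar s_\beta}{|s|^2}\,d\nu .$$

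The matrix $T(h)$ has trace $N$, so its largest eigenvalue $\Lambda(h)$ is at least $1$. Equality means that $T(h)$ is the identity, and then $h$ is called *balanced*. A balanced $h$ exists and is unique up to scale [2, 12]. We denote its form by $\omega_k$.

Let $A=\omega^{-1}\omega_h$, a nonnegative hermitian endomorphism of $TX$, and put

$$\eta_h=\det A,\qquad \sigma(h)=\int_X|\eta_h-1|\,d\nu,\qquad |\omega_h-\omega|=|A-I|,$$

with the Hilbert–Schmidt norm. For balanced $h$ we write $\eta_k$ and $\sigma_k$. We say that $h$ has *accuracy $\varepsilon$ with constant $C$* if

$$\sigma(h)\le C\varepsilon,\qquad 
\sup_{\lambda>0}\ \lambda\,\nu\{|\omega_h-\omega|>\lambda\}\le C\varepsilon,\qquad 
\int_X|\omega_h-\omega|\,d\nu\le C\varepsilon\log\Big(2+\frac1\varepsilon\Big).\tag{2.1}$$

The *regularity scale* $r(x)$ is the supremum of the $r$ such that, at every point of $B(x,r)$, we have $|\mathrm{Rm}|\le r^{-2}$ and the injectivity radius is at least $r$. It is a positive $1$-Lipschitz function. Set

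$$\mathcal E_k=\int_X\min\Big\{1,\ \frac{|\mathrm{Rm}|^2}{k^2}+\frac1{(kr^2)^3}\Big\}\,d\nu,\qquad 
\delta=\log^+\frac{\Lambda(h)\,k^nV}{N}.$$

**Theorem 2.1.** *Every $h$ has accuracy $\delta+\mathcal E_k$, with a constant depending only on $n$.*

No hypothesis is made on the geometry of $X$. A diameter bound eliminates the remaining geometric quantities.

**Theorem 2.2.** *If $\operatorname{diam}(X,\omega)\le D$, then every $h$ has accuracy $\log\Lambda(h)+k^{-2}$, with a constant $C(n,D)$. In particular*

$$\sigma_k\le \frac{C(n,D)}{k^2},\qquad \int_X|\omega_k-\omega|\,d\nu\le C(n,D)\,\frac{\log (k+1)}{k^2}.\tag{2.2}$$

**Corollary 2.3.** *Consider a flat polarized projective family of $n$-folds $X_t$ over a disc, $n\ge2$, with trivial relative canonical bundle. Suppose $X_t$ is smooth for $t\ne0$ and $X_0$ is normal with canonical singularities. Then the conclusions of Theorem 2.2 hold with one constant for all small $t$, including $t=0$.*

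*In particular, for the family (1.1) with $n\geq2$, the bounds (2.2) hold with a constant $C(n,\Psi)$ for all $k\ge1$ and all $|\psi|\le\Psi$, conifold points included.*

On $X_0$ the form $\omega$ is the singular Ricci-flat metric of [13], and integrals are taken over the regular locus.

## 3 Gaussian averages on Calabi–Yau manifolds

Put

$$f=\operatorname{tr}A-n,\qquad W=|A-I|,\qquad w=|f|+\min(1,W^2).$$

Since $[\omega_h]=[\omega]$, we have $\int f\,d\nu=0$. Since $A\ge0$, we have $W\le C(\sqrt w+w)$. Here and below, unspecified constants depend only on $n$. This section proves the following estimate.

**Proposition 3.1.** $\displaystyle\int_X w\,d\nu\le C(\delta+\mathcal E_k)$.

### 3.1 Basic setup

In this section, distances and curvature refer to the rescaled metric $k\omega$. We use the measure

$$\mu=\frac{(k\omega)^n}{(2\pi)^n n!}=k^nV\nu .$$

The definition of $\delta$ gives

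$$\int_X|\langle s,v\rangle|^2e^{-K}\,d\mu\le e^{\delta}\qquad\text{for every unit vector } v\in\mathbb C^N.\tag{3.1}$$

This is the only property of the T-map that we use.

**Lemma 3.2.** *There is $c_0\in(0,\frac1{100}]$ with the following property. Put $\rho(x)=c_0\sqrt k\,r(x)$. Each $x$ is the center of a holomorphic chart $\{|z|<2\rho(x)\}$ in which the matrix $g$ of $k\omega$ satisfies*

$$\det g=1,\qquad |g-I|\le\frac{|z|^2}{100\rho(x)^2},\qquad |g-I|^2\le C\,a(x)(1+|z|)^6,$$

*where $a=|\mathrm{Rm}|^2+\rho^{-6}$. The charts can be chosen to depend measurably on $x$.*

*Proof.* Rescale so that the regularity scale at $x$ is $1$. The Einstein equation bounds all derivatives of the curvature on $B(x,\frac12)$. Hence there is a holomorphic chart of definite size in which $g$, $g^{-1}$ and their derivatives are bounded [14, Prop. 1.2]. A cubic change of coordinates gives

$$g_{i\bar\jmath}=\delta_{ij}-R_{i\bar\jmath p\bar q}(x)z^p\bar z^q+O(|z|^3).$$

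By Ricci flatness, $\log\det g=2\operatorname{Re}H$ with $H$ holomorphic and $H=O(|z|^3)$. Replace $z^1$ by $\int_0^{z^1}e^H\,dz^1=z^1+O(|z|^4)$. This makes $\det g=1$ and preserves the expansion. Now shrink the ball and scale back.

One initial chart serves all nearby centers, and the later steps are continuous in the center. This gives measurability. ∎

The function $\rho$ is $c_0$-Lipschitz. In each chart, $\mu$ is exactly the measure $dm=\pi^{-n}d(\text{Lebesgue})$.

### 3.2 The local estimate

On $\mathbb C^n$ let $\Delta=\sum\partial_i\bar\partial_i$, and define

$$\gamma=e^{-|z|^2},\qquad \Gamma(t)=\int_{|z|>t}\gamma\,dm,\qquad 
\kappa(z)=2(n-1)!\int_{|z|}^\infty t^{1-2n}\,\Gamma(t)\,dt .$$

The mean $\overline v(t)$ of a function $v$ over the sphere $|z|=t$ satisfies

$$\overline v\,'(t)=2(n-1)!\;t^{1-2n}\int_{|z|<t}\Delta v\,dm.\tag{3.2}$$

Multiplying by $\Gamma$ and integrating gives $\int v\gamma\,dm-v(0)=\int\kappa\,\Delta v\,dm$. Thus $\kappa$ is a radially decreasing probability density with Gaussian decay. The Fourier transforms are

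$$\hat\gamma=e^{-\ell},\qquad \hat\kappa=\frac{1-e^{-\ell}}{\ell},\qquad \ell=|\xi|^2/4.\tag{3.3}$$

Let $B=\{|z|<\rho\}$, with $\rho$ larger than a dimensional constant. Let $s$ be a holomorphic map from a neighborhood of $\overline B$ to $\mathbb C^N\setminus\{0\}$ satisfying (3.1) on $(B,m)$. Put $\Theta=(\partial_i\bar\partial_jK)$ and

$$F=\int_B\kappa\operatorname{tr}\Theta\,dm-n+\delta+C_0\rho^{-6},\qquad 
b=c\int_B\gamma\,\Theta\,dm-I,$$

where $c=(\int_B|z_1|^2\gamma\,dm)^{-1}=1+O(\rho^{-6})$.

**Lemma 3.3.** *For suitable dimensional constants $C_0$, $C_1$ and $c_1\le1$:*

*(a) $F\ge0$.*

*(b) If $P:=F+|\operatorname{tr}b|\le1$, then $\operatorname{tr}\Theta(0)-n\le CP$ and $\Theta(0)\le(1+C\sqrt P)I$.*

*(c) If $F\le1$, then $\operatorname{tr}\Theta\le C_1$ on $\{|z|<c_1\}$.*

*Proof.* Let $u=\langle s,v\rangle\not\equiv0$ with $|v|=1$, and let $p$ be a probability density on $B$. Concavity of the logarithm and (3.1) give $\int p\log(|u|^2e^{-K}/p)\le\delta$, that is,

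$$\int p\log|u|^2\le\delta+\int pK+\int p\log p.\tag{3.4}$$

*Test densities.* On $B$ put

$$q=c(\gamma-e^{-\rho^2}),\qquad Q=c\int_{|z|^2}^{\rho^2}(e^{-t}-e^{-\rho^2})\,dt .$$

Then $0\le Q\le c\gamma$, both $Q$ and $dQ$ vanish on $\partial B$, and $q+\partial_1\bar\partial_1Q=c|z_1|^2\gamma$. Hence for $0\le\tau\le1$,

$$p_\tau=q+\tau\,\partial_1\bar\partial_1Q=(1-\tau)q+\tau c|z_1|^2\gamma$$

is a probability density, invariant under rotation of each coordinate.

The ratio $q/\gamma$ decreases with $|z|$, so $\int_{|z|>t}q\le\Gamma(t)$. Since $\Theta\ge0$, formula (3.2) and integration by parts give

$$\int p_\tau K-K(0)\le\int_B\kappa\operatorname{tr}\Theta+\tau(1+b_{1\bar1}).\tag{3.5}$$

Extend $p_\tau$ by zero. Then $p_\tau/\gamma-1$ differs from $\tau(|z_1|^2-1)$ by a function that is exponentially small in $L^2(\gamma\,dm)$ as $\rho\to\infty$. Using $\log t\le t-1$, we get

$$\int p_\tau\log p_\tau\le-\int|z|^2p_\tau+\int\Big(\frac{p_\tau}\gamma-1\Big)^2\gamma
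\le-n-\tau+2\tau^2+O(\rho^{-6}).\tag{3.6}$$

*Values.* Take $v=s(0)/|s(0)|$. By subharmonicity on complex lines, $K(0)=\log|u(0)|^2\le\int p_\tau\log|u|^2$. For $C_0$ large, (3.4)–(3.6) give

$$F+\tau\,b_{1\bar1}+2\tau^2\ge0\qquad(0\le\tau\le1).$$

Taking $\tau=0$ proves (a). If $F\le1$, take $\tau=\sqrt F$, or let $\tau\to0$ when $F=0$. As the first coordinate direction is arbitrary, we obtain

$$b\ge-3\sqrt F\,I.\tag{3.7}$$

*Derivatives.* Suppose $\Theta_{1\bar1}(0)>0$. Take $v$ along the component of $\partial_1s(0)$ orthogonal to $s(0)$. Then

$$u(0)=0,\qquad |\partial_1u(0)|^2=\Theta_{1\bar1}(0)\,e^{K(0)}.$$

Apply the sub-mean value inequality in $z_2,\dots,z_n$, and then to $u(z_1,0,\dots,0)/z_1$. This gives

$$\int p_1\log|u|^2\ge\log|\partial_1u(0)|^2+\int p_1\log|z_1|^2 .$$

Direct computation gives $\int p_1\log p_1=\int p_1\log|z_1|^2-(n+1)+O(\rho^{-6})$. With (3.4) and (3.5), and $C_0$ large, we conclude that

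$$\Theta_{1\bar1}(0)\le\exp(F+b_{1\bar1}).\tag{3.8}$$

This is trivially true if $\Theta_{1\bar1}(0)=0$.

If $P\le1$, then (3.7) and $|\operatorname{tr}b|\le P$ imply $|b|\le C\sqrt P$. So (3.8), applied in every direction, gives $\Theta(0)\le I+b+CP\,I$. This proves (b).

*Proof of (c).* If $F\le1$, then (3.2) gives $\overline K(t)-K(0)\le C$ for $t\le1$. Take $v=s(0)/|s(0)|$ again. Then $\log|u|^2\le K$, with equality at $0$. The Poincaré–Lelong formula yields

$$\int_0^1t^{1-2n}\operatorname{vol}_{2n-2}\big(\{u=0\}\cap\{|z|<t\}\big)\,dt\le C.$$

If $u$ has a zero at distance $d<\frac12$ from the origin, Lelong's inequality bounds this volume below by $C^{-1}t^{2n-2}$ for $t\ge2d$. Hence $\log(1/2d)\le C$. So $u$ has no zeros on a ball $\{|z|<4c_1\}$ of definite size, with $4c_1\le 1$.

On that ball $\log|s/u|^2$ is nonnegative and plurisubharmonic, with spherical means $\overline K(t)-K(0)\le C$. It is therefore bounded on $\{|z|<2c_1\}$. Since $|s/u|\geq1$, Cauchy's estimate gives $\operatorname{tr}\Theta\le|\partial(s/u)|^2\le C_1$ on $\{|z|<c_1\}$. ∎

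### 3.3 Averaging operators

Let $X_M=\{\rho\ge M\}$, where $M$ is large. Write $\|\cdot\|$ and $\|\cdot\|_M$ for the $L^1(\mu)$ norms on $X$ and $X_M$. The symbol $o(1)$ denotes a quantity that tends to zero as $M\to\infty$, uniformly in $X$, $L$, $k$ and $h$.

For a radial function $j$ on $\mathbb C^n$, define in the chart centered at $x$

$$J_jv(x)=\int_{|z|<\rho(x)}j\,v\,dm .$$

Define $\chi\ge0$ by the identity $\int_{X_M}J_\kappa v\,d\mu=\int_X\chi v\,d\mu$.

**Lemma 3.4.**

*(a) If $|j|\le j^*$ with $j^*$ radial and nonincreasing, then $\|J_jv\|_M\le C\|j^*\|_{L^1}\|v\|$.*

*(b) $\chi\le1+o(1)$ on $X$, and $\chi\ge1-o(1)$ on $X_{2M}$.*

*(c) $\|J_\gamma v\|_{2M}\le C\|J_\kappa v\|_M+o(1)\|v\|$.*

*Proof.* The kernel of $J_j$ is at most $j^*(d(x,y)/2)$ in absolute value. By Bishop's volume bound, its integral in $x$ is at most $C\|j^*\|_{L^1}$. This proves (a).

Next fix continuous, compactly supported radial functions $j,j'$. On a ball of any fixed radius, the charts centered in $X_{M/2}$ preserve measure, and preserve distances up to a factor $1+o(1)$. So for $x\in X_M$ the kernel of $J_j$ is $j(d(x,y))+o(1)\mathbf 1_{d(x,y)\le R}$, with $R$ depending on $j$. Integrating in a chart, we find:

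- The integral of its absolute value over $x\in X_M$ is at most $\|j\|_{L^1}+o(1)$.
- For $y\in X_{2M}$, its integral over $x\in X_M$ is $\int j\,dm+o(1)$.
- $\|J_jJ_{j'}v-J_{j*j'}v\|_{2M}\le o(1)\|v\|$.

Given $\theta>0$, truncate $\kappa$ and $\gamma$ from above and below. This gives continuous, compactly supported $\kappa',\gamma'$ such that $\kappa-\kappa'$ and $\gamma-\gamma'$ are nonnegative, radially nonincreasing, and of integral less than $\theta$. The proof of (a) and the first two properties give (b) up to an error $C\theta$, and $\theta$ is arbitrary.

By (3.3), $\gamma=\zeta*\kappa$, where $\hat\zeta=\ell/(e^\ell-1)$. Thus $\zeta$ is a radial Schwartz function. Choose a continuous, compactly supported radial $\zeta'$ with $\|\zeta-\zeta'\|_{L^1}<\theta$. Then $\|\gamma'-\zeta'*\kappa'\|_{L^1}\le C\theta$.

For large $M$, the values of $J_{\zeta'}$ on $X_{2M}$ depend only on its argument on $X_M$. Therefore

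$$\|J_\gamma v\|_{2M}\le\|J_{\zeta'}J_{\kappa'}v\|_{2M}+(C\theta+o(1))\|v\|
\le C\|J_\kappa v\|_M+(C\theta+o(1))\|v\| .$$

Again $\theta$ is arbitrary, which proves (c). ∎

### 3.4 The global estimate

We now prove Proposition 3.1. Call a quantity *negligible* if it is at most

$$C(M)\,(\delta+\mathcal E_k)\,\mu(X)+o(1)\|w\| .$$

It suffices to show that $\|w\|$ is negligible. Indeed $\|w\|$ is finite, so we can then fix $M=M(n)$ and absorb the last term.

On $X_M$ we have $a\le1$, and outside $X_{4M}$ we have $a\ge(4M)^{-6}$. Hence $C(M)\|a\|_M$ and $\mu(X\setminus X_{4M})$ are negligible.

Applying Lemma 3.3 in the chart at $x$ defines $F(x)$, $b(x)$ and $P(x)$ for $x\in X_M$. In this chart $\Theta$ is the matrix of $k\omega_h$, and $\Theta(0)$ represents $A(x)$.

**Step 1: comparing traces.** Since $\det g=1$, we have $\operatorname{tr}g-n=O(|g-I|^2)$. Also $f=\operatorname{tr}(g^{-1}(\Theta-g))$. Using $W\le C(\sqrt w+w)$, we get

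$$|\operatorname{tr}\Theta-n-f|\le C\big(|g-I|^2+|g-I|\,W\big)
\le CM|g-I|^2+C\Big(\frac1M+\frac{|z|^2}{M^2}\Big)w .$$

Integrate against $\kappa$ and $\gamma$. With $j=(1+|z|^2)(\kappa+\gamma)$, this gives

$$|F-J_\kappa f|+|\operatorname{tr}b-J_\gamma f|\le\delta+CMa+\frac CM\,J_jw .$$

By Lemma 3.4(a),

$$\|F-J_\kappa f\|_M\quad\text{and}\quad\|\operatorname{tr}b-J_\gamma f\|_M\quad\text{are negligible.}\tag{3.9}$$

**Step 2: using the cohomology class.** Let $Z=X\setminus X_{2M}$. Since $\int f\,d\mu=0$,

$$\int_{X_M}J_\kappa f\,d\mu=\int_X(\chi-1)f\,d\mu .$$

By Lemma 3.4(b), the integrand on the right is at most $o(1)|f|$ on $X_{2M}$. On $Z$ it is at most $o(1)|f|-(1-\chi)_+\operatorname{tr}A+n$. With (3.9), it follows that

$$\int_{X_M}F\,d\mu+\int_Z(1-\chi)_+\operatorname{tr}A\,d\mu\quad\text{is negligible.}\tag{3.10}$$

Both integrands are nonnegative, so each term is negligible. In particular $\|F\|_M$ is negligible, and by (3.9) so is $\|J_\kappa f\|_M$. Lemma 3.4(c) and (3.9) now show that

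$$\|P\|_{2M}\quad\text{is negligible.}\tag{3.11}$$

**Step 3: the region of small regularity scale.** If the ball $\{|z|<\rho(x)\}$ meets $Z$, then $\rho(x)<2M+2c_0\rho(x)$, so $\rho(x)<4M$. Since $J_\kappa1\le1$,

$$\int_Z\chi\operatorname{tr}A\,d\mu\le\int_{X_M\setminus X_{4M}}J_\kappa(f+n)\,d\mu
\le\|J_\kappa f\|_M+n\,\mu(X\setminus X_{4M}).$$

Together with (3.10), this shows that $\int_Z\operatorname{tr}A\,d\mu$ is negligible.

**Step 4: exceptional points of the regular region.** Let $S=\{x\in X_{2M}:P>1\}$. Its measure is negligible by (3.11). Let $Y=\{x\in X_{2M}:\operatorname{tr}A>2C_1\}$.

If $x\in Y$ and $d(x,y)<c_1/2$, then $y\in X_M$. In the chart at $y$, the point $x$ has $|z|<c_1$ and $\operatorname{tr}\Theta>C_1$. So $F(y)>1$ by Lemma 3.3(c).

The balls $B(x,c_1/2)$ have measure bounded below, and $\kappa$ is bounded below on the unit ball. Fubini's theorem therefore gives

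$$\int_Y\operatorname{tr}A\,d\mu
\le C\int_{X_M\cap\{F>1\}}\Big(\int_{B(y,c_1/2)}\operatorname{tr}A\,d\mu\Big)d\mu(y)
\le C\int_{X_M\cap\{F>1\}}(F+n)\,d\mu\le C\|F\|_M .$$

Hence $\int_S\operatorname{tr}A\,d\mu\le2C_1\mu(S)+C\|F\|_M$ is negligible.

**Step 5: conclusion.** On $X_{2M}\setminus S$, Lemma 3.3(b) gives $f_+\le CP$. On $Z\cup S$ we use $f_+\le\operatorname{tr}A$. So $\|f\|=2\|f_+\|$ is negligible.

On $X_{2M}\setminus S$, each eigenvalue of $A-I$ is at most $C\sqrt P$, and their sum is $f$. Thus $W\le C(\sqrt P+|f|)$, and $\min(1,W^2)\le C(P+|f|)$ there. The remaining set $Z\cup S$ has negligible measure. So $\|w\|$ is negligible. ∎

## 4 Error bounds

### 4.1 Volume forms and metrics

We deduce Theorem 2.1. Put $\varepsilon=\delta+\mathcal E_k$.

If $W\le1$, then $\det A=1+f+O(W^2)$. If $W>1$, then $(1-\det A)_+\le1\le w$. Since $\int\eta_h\,d\nu=1$, Proposition 3.1 gives

$$\sigma(h)=2\int(1-\eta_h)_+\,d\nu\le C\int w\,d\nu\le C\varepsilon .$$

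For the metric we need a weak-type inequality with a constant independent of the geometry. Its proof adapts the obstacle decomposition that Ouyang, Spector and Stockdale [15] used for Riesz transforms. Here $\Delta=g^{i\bar\jmath}\partial_i\bar\partial_j$ is the Laplacian of $\omega$, and norms refer to $\nu$.

**Lemma 4.1.** *For a smooth real function $u$ and $\lambda>0$, we have $\nu\{|\partial\bar\partial u|>\lambda\}\le2\|\Delta u\|_{L^1}/\lambda$.*

*Proof.* Let $f=\Delta u$. Since $\int f\,d\nu=0$, the convex functional

$$\int\Big(\tfrac12|\partial v|^2+\frac\lambda j\log\cosh(jv)-fv\Big)d\nu$$

is coercive for each $j\geq1$. Its minimizer $v_j$ is smooth and solves $-\Delta v_j+q_j=f$, where $q_j=\lambda\tanh(jv_j)$. Testing against monotone approximations of $\operatorname{sign}v_j$ gives $\|q_j\|_{L^1}\le\|f\|_{L^1}$.

Since $\int q_j\,d\nu=0$, each $v_j$ vanishes somewhere. Also $\Delta v_j$ is uniformly bounded. Along a subsequence, $v_j\to v$ uniformly and weakly in $W^{2,2}$, and $q_j\to q$ weakly. In the limit,

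$$\Delta(u+v)=q,\qquad |q|\le\lambda,\qquad \|q\|_{L^1}\le\|f\|_{L^1},\qquad |q|=\lambda\ \text{ on }\{v\ne0\}.$$

Thus $\nu\{v\ne0\}\le\|f\|_{L^1}/\lambda$. On $\{v=0\}$ we have $\partial\bar\partial v=0$ almost everywhere. On a compact Kähler manifold, integration by parts gives

$$\int|\partial\bar\partial(u+v)|^2\,d\nu=\int q^2\,d\nu\le\lambda\|f\|_{L^1}.$$

Chebyshev's inequality finishes the proof. ∎

Apply this to $\omega_h-\omega=i\partial\bar\partial u$, for which $\Delta u=\operatorname{tr}A-n$. Proposition 3.1 gives the second bound in (2.1). Finally $(W-1)_+\le Cw$, so

$$\int W\,d\nu\le\int_0^1\min\Big(1,\frac{C\varepsilon}\lambda\Big)d\lambda+C\varepsilon\le C\varepsilon\log\Big(2+\frac1\varepsilon\Big).$$

This proves Theorem 2.1. ∎

### 4.2 Uniformity in moduli

*Proof of Theorem 2.2.* Constants may now depend on $n$ and $D$. We have $L^n\ge1$, and Bishop's inequality gives $L^n\le C$. By Bishop–Gromov, unit balls have volume bounded below, and boundedly many of them cover $X$.

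We use two estimates of Jiang and Naber [16]. On a Ricci-flat manifold with $\operatorname{vol}B(p,1)\ge v$:

- $\int_{B(p,1)}|\mathrm{Rm}|^2\le C(n,v)$.
- The points of $B(p,1)$ with harmonic radius less than $t$ have volume at most $C(n,v)\,t^4$.

For Einstein metrics, elliptic regularity bounds $r$ below by a fixed multiple of the harmonic radius. Hence $\int|\mathrm{Rm}|^2\,d\nu\le C$, and $\nu\{r<t\}\le Ct^4$ for all $t>0$. It follows that

$$\mathcal E_k\le\frac C{k^2}+\int_0^1\nu\{r<k^{-1/2}t^{-1/6}\}\,dt
\le\frac C{k^2}\Big(1+\int_0^1t^{-2/3}\,dt\Big)\le\frac C{k^2}.$$

By Kodaira vanishing, $N=\chi(X,L^k)$. The coefficient of $k^{n-1}$ in this polynomial vanishes because $c_1(X)=0$. By Kollár and Matsusaka [17], all its coefficients are bounded in terms of $n$, $L^n$ and $K_X\cdot L^{n-1}=0$. Thus $|N-k^nV|\le Ck^{n-2}$, and $\delta\le\log\Lambda(h)+C/k^2$. Now apply Theorem 2.1. ∎

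*Proof of Corollary 2.3.* For such a family, Rong and Zhang [18] proved two facts. The diameters of the Ricci-flat metrics on $X_t$ are bounded as $t\to0$. These metrics also converge smoothly, on compact subsets of $X_0^{\rm reg}$, to the singular Ricci-flat metric. The first fact and Theorem 2.2 cover $t\ne0$.

Fix $k$ and $h$ on $X_0$. Kawamata–Viehweg vanishing shows that an orthonormal basis extends to a basis on nearby fibres. Declaring it orthonormal defines $h_t$.

The probability measures $\nu_t$ converge locally smoothly on $X_0^{\rm reg}$, which has full $\nu_0$ measure. They therefore converge weakly on the total space, and $\Lambda(h_t)\to\Lambda(h)$. The endomorphisms $A_t$ converge locally uniformly on $X_0^{\rm reg}$. By Fatou's lemma, all three bounds in (2.1) pass to $t=0$.

A balanced $h$ exists on $X_0$ by [2, Prop. 3]. Its hypothesis, the integrability of logarithms of sections, holds because $\nu_0$ has bounded density on a resolution.

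The fibres of (1.1) are smooth unless $\psi^{n+2}=1$, when they have only nodes. Nodes are canonical for $n\ge2$. Near a smooth fibre the diameter is locally bounded, so compactness of $\{|\psi|\le\Psi\}$ gives the last assertion. ∎

### 4.3 Sharpness

The exponent in the bound for $\sigma_k$ cannot be raised, even for one smooth manifold. This follows from the classical asymptotics.

Fix $X$. By [5], $\omega_k\to\omega$ smoothly. We may therefore apply the Bergman expansion uniformly [19, Thm. 4.1.1] to $\omega_k$, with the auxiliary weight $\eta_k^{-1}$. The balanced condition becomes

$$\eta_k\big(1+b_1/k+b_2/k^2+O(k^{-3})\big)=\text{const}$$

in every $C^l$ norm. Here $b_1$ is a constant multiple of $\Delta_{\omega_k}\log\eta_k$. By Lu's formula [20], $b_2\to c_n|\mathrm{Rm}|^2$ with $c_n>0$.

This identity and $\int\eta_k\,d\nu=1$ first give $\log\eta_k=O(k^{-1})$, and then $\log\eta_k=O(k^{-2})$, in every $C^l$ norm. So $b_1/k=O(k^{-3})$, and

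$$\lim_{k\to\infty}k^2\sigma_k=c_n\int_X\Big|\,|\mathrm{Rm}|^2-\int_X|\mathrm{Rm}|^2d\nu\,\Big|\,d\nu .$$

The limit is positive unless $|\mathrm{Rm}|$ is constant. For an example, take a projective Kummer surface with exceptional curves $E_i$. Let $L=lH-\sum E_i$, where $H$ is pulled back from an ample class on the orbifold and $l$ is large. The mean of $|\mathrm{Rm}|^2$ is a fixed multiple of $c_2(X)/L^2=O(l^{-2})$.

On the other hand, the holomorphic sphere $E_1$ has area independent of $l$. The Gauss equation and Gauss–Bonnet then bound $\max|\mathrm{Rm}|$ below independently of $l$. So $|\mathrm{Rm}|$ is not constant.

### 4.4 Discussion

The cost analysis in [3] assumes that accuracy $\varepsilon$ requires $k\sim\varepsilon^{-1/2}$. Corollary 2.3 shows that this level suffices for $\sigma_k$, with one constant on any bounded part of the family (1.1). The conifold does not change the rate.

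Theorem 2.2 also provides a stopping rule. Once $\Lambda(h)\le1+k^{-2}$, the metric has the same guaranteed order of accuracy as the exact fixed point. The residual enters with no factor of $k$, and it does not matter how $h$ was found. It must be evaluated with the true measure $\nu$, so any Monte Carlo error in $\Lambda(h)$ has to be added.

The results have some limits. We have not computed the constants, and $C(n,D)$ inherits the non-explicit constant of [16]. On a fixed smooth manifold, [4, 5] give convergence in stronger norms than ours. We do not know whether the logarithm in (2.2) is needed. Finally, the diameter is unbounded at the large complex structure limit. Theorem 2.1 still applies there, and reduces the error bound to an estimate for the distribution of the regularity scale.

## References

[1] S.-T. Yau, "On the Ricci curvature of a compact Kähler manifold and the complex Monge–Ampère equation. I," *Comm. Pure Appl. Math.* **31** (1978) 339–411.

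[2] S. K. Donaldson, "Some numerical results in complex differential geometry," math/0512625.

[3] M. R. Douglas, R. L. Karp, S. Lukic and R. Reinbacher, "Numerical Calabi-Yau metrics," hep-th/0612075.

[4] X. Wang, "Canonical metrics on stable vector bundles," *Comm. Anal. Geom.* **13** (2005) 253–285.

[5] J. Keller, "Ricci iterations on Kähler classes," *J. Inst. Math. Jussieu* **8** (2009) 743–768.

[6] M. Headrick and A. Nassar, "Energy functionals for Calabi-Yau metrics," arXiv:0908.2635.

[7] R. Berman, S. Boucksom, V. Guedj and A. Zeriahi, "A variational approach to complex Monge–Ampère equations," arXiv:0907.4490.

[8] S. Zhou, "On the convergence rate of Bergman metrics," arXiv:2112.08883.

[9] P. Berglund, T. Hübsch, V. Jejjala, V. Mirjanić and C. Mishra, "Balanced metric potentials at the large complex structure limit," arXiv:2612.10751.

[10] M. R. Douglas, J. Gómez-Serrano, F. Lehmann, D. Platt and Y. Qi, "A constructive computer-assisted existence proof for a Calabi–Yau metric," arXiv:2611.16908.

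[11] R. Berman, "Bergman kernels and local holomorphic Morse inequalities," *Math. Z.* **248** (2004) 325–344.

[12] J.-P. Bourguignon, P. Li and S.-T. Yau, "Upper bound for the first eigenvalue of algebraic submanifolds," *Comment. Math. Helv.* **69** (1994) 199–207.

[13] P. Eyssidieux, V. Guedj and A. Zeriahi, "Singular Kähler–Einstein metrics," *J. Amer. Math. Soc.* **22** (2009) 607–639.

[14] G. Tian and S.-T. Yau, "Complete Kähler manifolds with zero Ricci curvature. I," *J. Amer. Math. Soc.* **3** (1990) 579–609.

[15] Y. Ouyang, D. Spector and C. B. Stockdale, "A dimension-free weak-type (1,1) bound for the vector Riesz transform on $\mathbb R^n$," arXiv:2608.18068.

[16] W. Jiang and A. Naber, "$L^2$ curvature bounds on manifolds with bounded Ricci curvature," *Ann. of Math.* **193** (2021) 107–222, arXiv:1605.05583, §1.1.

[17] J. Kollár and T. Matsusaka, "Riemann–Roch type inequalities," *Amer. J. Math.* **105** (1983) 229–252.

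[18] X. Rong and Y. Zhang, "Continuity of extremal transitions and flops for Calabi–Yau manifolds," with an appendix by M. Gross, *J. Differential Geom.* **89** (2011) 233–269.

[19] X. Ma and G. Marinescu, *Holomorphic Morse Inequalities and Bergman Kernels*, Birkhäuser, 2007.

[20] Z. Lu, "On the lower order terms of the asymptotic expansion of Tian–Yau–Zelditch," *Amer. J. Math.* **122** (2000) 235–273.
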